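# Streaming Random Walks on Directed Graphs in Nearly Linear Space and Polylogarithmically Many Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of sampling a $T$-step random walk on an $n$-vertex directed graph given as a dynamic stream. We give an algorithm that outputs the entire walk, up to inverse polynomial error in total variation, using $\tilde O(n+T)$ space and $O(\log^5(nT))$ passes. For any constant $\alpha\in(0,1)$ it can instead run in $O(\alpha^{-5})$ passes and $\tilde O((n+T)(nT)^{\alpha})$ space. Earlier algorithms needed $\tilde O(\sqrt T)$ passes for nearly linear space [Das Sarma et al.'11], or $\tilde O(n\sqrt T)$ space for a constant number of passes [Chen et al.'21]. Chen et al. asked whether polylogarithmically many passes suffice in nearly linear space.

The main tool is a bucketing of the vertices of an arbitrary directed graph, obtained by ball carving in a directed form of effective resistance. Each bucket comes with a surrounding region. The regions overlap little, and the walk rarely travels from a bucket to the outside of its region. This lets us first sample an outline of the walk, and then spend memory only on the buckets that it actually visits.

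## 1 Introduction

Random walks underlie algorithms for ranking, clustering and sampling, and they are awkward to simulate in a stream, because the edge needed next may already have gone by. The basic remedy is to draw a *stack* of independent random out-neighbors for every vertex, and then walk in memory by popping the stacks. Stacks of height $T$ give a one-pass algorithm with $\tilde O(nT)$ space, which is optimal for $T\le n$ [9]. Das Sarma, Gollapudi and Panigrahy [7] reduced the space to $\tilde O(n)$ by using $\tilde O(\sqrt T)$ passes.

Chen, Kol, Paramonov, Saxena, Song and Yu [4] showed that two passes and $\tilde O(n\sqrt T)$ space suffice. They also proved that $p=O(1)$ passes require $\tilde\Omega(nT^{1/p})$ space when $T=n^{c}$ for a constant $c\in(0,1]$. They named the space complexity beyond two passes as their most significant open question, and asked in particular whether $\tilde O(n)$ space is possible with $\mathrm{polylog}(T)$ passes. As far as we know, this was open even for undirected graphs.

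The difficulty is that a vertex can be visited with small probability, but very often if it is visited at all. Tall stacks for all such vertices do not fit in memory. We show how to learn which of them the walk will visit before the walk is generated.

**Our result.** The input is a directed graph with integer weights in $[0,W]$, given by a stream of weight increases and decreases.

**Theorem 1 (Streaming Random Walks).** *Let $s$ be a vertex, let $T,k\ge1$ be integers, let $\epsilon\in(0,1)$, and put $\Lambda=\lceil\log_2(4nTW/\epsilon)\rceil$. There is an algorithm that makes $O(k^5)$ passes, uses*
$$(n+T)\cdot 2^{\Lambda/k}\cdot\Lambda^{O(1)}$$
*bits of space, and outputs a sequence $(v_0,\dots,v_T)$ whose law is within total variation distance $\epsilon$ of the $T$-step random walk from $s$.*

The additive $T$ is the length of the output. Consider the regime of [4], where $T=n^c\le n$, and let $W,1/\epsilon\le n^{O(1)}$.

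- Taking $k=\Lambda$ gives $\tilde O(n)$ space and $O(\log^5T)$ passes, which answers their question.
- Taking $k$ constant shows that the number of passes needed for space $\tilde O(nT^\alpha)$ is $(1/\alpha)^{\Theta(1)}$.

We do not determine the exact exponent in this tradeoff, nor the optimal space for three passes.

**Effective resistance, bucketing, and shortcutting.** Our starting point is the bucketing method of Kapralov, Nouri, Sidford and Tardos [13]. They read approximate effective resistances off a coarse sparsifier, carve the vertices into balls, and run electrical computations bucket by bucket, at nearly linear total cost. They use this to recover edges of a sparsifier. We use it to decide where to store samples.

Using a linear solve to jump to the exit of a region is due to Kelner and Mądry [14]. Mądry, Straszak and Tarnawski [17] combined it with effective resistance clustering. Our way of growing regions around cores is taken from Schild [18], who obtains overlap $n^{o(1)}$ in undirected graphs, and carving in rounds goes back to Awerbuch and Peleg [3]. These spanning tree algorithms discard the steps that they skip, whereas we must output them. Filling in a walk by conditioning on endpoints is also a known idea (see [1]). What we add is a bucketing with polylogarithmic parameters for every directed graph, and a recursion whose depth is bounded by its overlap.

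**Prior work.** Jin [9] gave nearly tight one-pass bounds for undirected graphs. Random walks have also been simulated in random-order streams [10] and in massively parallel computation [15].

Our linear solver is a streaming adaptation of the directed Laplacian solvers of Cohen et al. [5, 6]. The rescaling, the notion of approximation and the use of expander decompositions are theirs. We also use effective resistance sampling [19] and the chain of coarse sparsifiers of [16, 12]. Our sampler for rows of an inverse follows precision sampling [2] and perfect $\ell_p$ sampling [8]. We prove the versions that we need.

## 2 Preliminaries

**General Notation.** The vertex set is $V$ and the transition matrix is $P(u,v)=w_{uv}/\sum_y w_{uy}$. A vertex with no outgoing edge is given a self-loop. We write $\chi_v$ for the indicator vector of $v$, and $\mathbf b_{uv}=\chi_u-\chi_v$. For a matrix $X$, we write $X_{U,U'}$ for a submatrix and $X_U$ for $X_{U,U}$.

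Fix an integer $B\in[4,2^\Lambda]$ and let $\kappa=\lceil\Lambda/\log_2B\rceil$. A reader interested only in nearly linear space may take $B=4$. The notation $\hat O(\cdot)$ hides a factor $(B\Lambda)^{O(1)}$.

"With high probability" (w.h.p.) means with probability $1-2^{-c\Lambda}$, where the constant $c$ is as large as we wish. All union bounds are over $2^{O(\Lambda)}$ events. Numbers are kept to $\Lambda^{O(1)}$ bits, which makes rounding negligible against every tolerance below. Only passes and space are counted.

**Killed Walks.** For $\gamma>0$ let $Q=P/(1+\gamma)$ and $\ell=1+1/\gamma$. At each step, the *killed walk* dies with probability $1/\ell$ and otherwise moves according to $P$. We take $\gamma=1/T$, except in Section 3.3.

The weight of a path is the product of the entries of $Q$ along it. Paths may repeat vertices. For $U\subseteq V$ let
$$N_U=(I-Q_U)^{-1},\qquad N=N_V,\qquad g_v=N(v,v).$$
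Then $N_U(a,b)$ is the total weight of the paths from $a$ to $b$ inside $U$. The *bridge* from $a$ to $b$ in $U$ is such a path, drawn with probability proportional to its weight.

The expected number of visits to $x$ by the killed walk from $y$ is $N(y,x)$, and the rows of $N$ sum to $\ell$. The probability that this walk visits $x$ is $h_x(y)=N(y,x)/g_x$.

**Effective Resistance.** A vector $\pi$ is a *scaling* if $\nu^\top=\pi^\top(I-Q)$ is a probability vector with all entries at least $1/(2n)$. The killed walk started from $\nu$ is the *$\nu$-walk*. It visits $v$ exactly $\pi_v$ times in expectation, so $\pi\ge\nu$ and $\sum_v\pi_v=\ell$. Define
$$\Pi=\mathrm{diag}(\pi),\qquad K=\Pi(I-Q),\qquad \Gamma=K^{-1},\qquad \rho_x=\Gamma(x,x).$$
The matrix $K$ is a grounded directed Laplacian, and $\rho_x$ is the resistance from $x$ to the ground.

**Fact 1.**

1. *The $\nu$-walk visits $x$ with probability $1/\rho_x$. In particular $1\le\rho_x\le2n$.*
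2. *$h_x(y)=\Gamma(y,x)/\rho_x$.*
3. *The $\nu$-walk read backwards is a killed Markov chain. In that chain, the probability of visiting $x$ from $y$ is $h^*_x(y)=\Gamma(x,y)/\rho_x$.*

*Proof.* Since $\Gamma=N\Pi^{-1}$, we have $\rho_x=g_x/\pi_x$, which gives (1) and (2). Let $Q^*=\Pi^{-1}Q^\top\Pi$. Its row $y$ sums to $1-\nu_y/\pi_y$. A trajectory $x_0,\dots,x_t$ of the $\nu$-walk has probability
$$\nu_{x_0}\prod_iQ(x_{i-1},x_i)\cdot\frac1\ell=\frac{\pi_{x_t}}{\ell}\prod_iQ^*(x_i,x_{i-1})\cdot\frac{\nu_{x_0}}{\pi_{x_0}}.$$
So the reversal has transition matrix $Q^*$, and (3) follows from $(I-Q^*)^{-1}=\Pi^{-1}N^\top\Pi$. ∎

We carve balls with respect to
$$d_x(y)=1-\frac{\min\{\Gamma(y,x),\Gamma(x,y)\}}{\Gamma(x,x)}=1-\min\{h_x(y),h_x^*(y)\}.$$
This is a normalized effective resistance. Indeed, if $R_{xy}=\mathbf b_{xy}^\top K^{-1}\mathbf b_{xy}$ and $\rho_x=\rho_y$, then $R_{xy}/(2\rho_x)\le d_x(y)\le R_{xy}/\rho_x$.

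**Spectral Approximation.** Fix $U\subseteq V$ and let $A$ be the off-diagonal part of $(\Pi Q)_U$. The row sums $r_u$ of $K_U$ are positive, and its column sums $c_u$ are at least $1/(2n)$. Therefore
$$\|x\|_K^2:=x^\top K_Ux=\tfrac12\sum_{u,v}A_{uv}(x_u-x_v)^2+\tfrac12\sum_u(r_u+c_u)x_u^2 \tag{1}$$
defines a norm, which is within a factor $2^{O(\Lambda)}$ of the Euclidean norm. We call $\tilde K$ a *$\beta$-approximation* of $K_U$ if
$$|x^\top(\tilde K-K_U)y|\le\beta\|x\|_K\|y\|_K\quad\text{for all }x,y.$$

**Fact 2.** *Let $\tilde K$ be a $\beta$-approximation of $K_U$ with $\beta\le1/2$. Then $\tilde K$ is invertible and $\|(I-\tilde K^{-1}K_U)x\|_K\le2\beta\|x\|_K$. If $U=V$, then $\tilde\Gamma=\tilde K^{-1}$ satisfies*
$$|\tilde\Gamma(y,x)-\Gamma(y,x)|\le2\beta\sqrt{\rho_x\rho_y}.$$

*Proof.* We have $z^\top\tilde Kz\ge\frac12\|z\|_K^2$, so $\tilde K$ is invertible. For $z=(I-\tilde K^{-1}K_U)x$ this gives
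$$\tfrac12\|z\|_K^2\le z^\top(\tilde K-K_U)x\le\beta\|z\|_K\|x\|_K.$$
Next, $\|\Gamma\chi_x\|_K^2=\|\Gamma^\top\chi_x\|_K^2=\rho_x$. The first part applied to $\Gamma\chi_x$ gives $\|\tilde\Gamma\chi_x\|_K\le2\sqrt{\rho_x}$. Now use $\Gamma-\tilde\Gamma=\Gamma(\tilde K-K)\tilde\Gamma$. ∎

## 3 Main result

Section 3.1 explains the approach informally. Section 3.2 states the algorithm and analyzes it with exact sampling. Section 3.3 builds the required sketches from the stream, and Section 3.4 proves Theorem 1.

### 3.1 Overview of the approach

It suffices to sample a killed walk, since it survives $T$ steps with constant probability. A stack of height about $g_v$ is enough for a vertex $v$, but $\sum_vg_v$ can be much larger than $n+T$. Stacks proportional to the expected number of visits fit in memory, but they can run out.

**Example 1 (One Trap Among Many).** Let $T=n$, and let $s$ have an edge into each of $\sqrt n$ disjoint dense random graphs on $\sqrt n$ vertices, which we call traps. Every vertex has $O(1)$ expected visits, yet each vertex of the chosen trap is visited about $\sqrt n$ times. Once the trap is known, $\tilde O(n)$ samples suffice.

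**Example 2 (A Network of Traps).** Take $n^{2/3}$ traps on $n^{1/3}$ vertices, each with a few edges to other traps. A walk of $n$ steps meets about $n^{1/3}$ traps. Discovering them one at a time takes that many passes.

> Can we find the traps on the walk without simulating its steps inside them?

**Ball carving in effective resistance.** We group the vertices into buckets in which each vertex is likely to lead to each other one. If the walk enters a bucket $C$, it can be expected to spend about $\sum_{v\in C}g_v$ steps there. So we can afford full stacks for *all visited buckets*.

We also give $C$ a region $U_C\supseteq C$, so that the walk goes from $C$ to the outside of $U_C$ only a few times, and each vertex lies in few regions. To achieve this we carve large balls first. A trip between two balls is then charged to the earlier one, whose boundary is rarely crossed.

**Skipping and filling in.** When the walk enters a bucket that has no stacks, we jump to its exit from the region. Few jumps are needed per bucket, so they can be prepared in advance.

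Each skipped part is a bridge inside $U_C$. We sample all these bridges recursively and in parallel, now with stacks for $C$. Nested bridges belong to distinct buckets whose regions share a vertex. So the depth of the recursion is at most the overlap of the regions.

### 3.2 Our algorithm and proof of main result

**Definition 1.** Let $C\subseteq U\subseteq V$. A time $t$ is a *departure* from $(C,U)$ if the walk is in $C$ at time $t$ and then dies or leaves $U$ before it visits $C$ again.

**Recursive sampling.** A *piece* is a tuple $(U,a,b,\mathcal O)$. It stands for a bridge from $a$ to $b$ in the *domain* $U$ that has not been sampled yet. Here $\mathcal O$ is a set of buckets, and their vertices are called *open* in this piece. Let $\bot$ be a stop symbol, and put
$$\phi(u)=N_U(u,b),\qquad q(z,y)=Q(z,y)\phi(y)\ \ (y\in U),\qquad q(z,\bot)=\mathbf 1[z=b].$$
For $u$ with $\phi(u)>0$ we use two distributions. A *step* from $u$ is an element $y\in U\cup\{\bot\}$ drawn with probability
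$$q(u,y)/\phi(u). \tag{2}$$
For $u\in S\subseteq U$, a *jump* from $u$ through $S$ is a pair $(z,y)$ with $z\in S$ and $y\in(U\setminus S)\cup\{\bot\}$, drawn with probability
$$N_S(u,z)\,q(z,y)/\phi(u). \tag{3}$$
Both sum to one. To see this, split a path from $u$ to $b$ after its first vertex, or after its longest prefix in $S$.

A *table* for $S$ holds one jump from each such $u\in S$. Its entries may be arbitrarily correlated, because we read at most one entry of each table. Below, $M=\hat O(1)$ is the bound from Lemma 2.

**Algorithm 1: SampleWalk$(s)$**

1. Obtain buckets $C$ and regions $U_C$ from Algorithm 2.
2. Draw $b$ with probability $N(s,b)/\ell$. Start a list with the single piece $(V,s,b,\emptyset)$.
3. While the list contains a piece, run one *generation*. That is, for all pieces $(U,a,b,\mathcal O)$ in parallel:
   - (a) For each open $v\in U$, draw a stack of $\Theta(\Lambda g_v)$ independent steps from $v$.
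   - (b) For each bucket $C\notin\mathcal O$ that meets $U$, draw $M+1$ independent tables for $U\cap U_C$.
   - (c) Set $u\gets a$, and repeat the following until $u=\bot$.
     - If $u$ is open, pop $y$ from its stack and emit the vertex $u$.
     - Otherwise let $C$ be the bucket of $u$. Read the jump $(z,y)$ from $u$ in an unused table of $C$, and emit the *child* piece $(U\cap U_C,\,u,\,z,\,\mathcal O\cup\{C\})$.
     - Set $u\gets y$.
   - (d) Replace the piece by the emitted sequence.
4. Return the list.

**Bucketing.** Let $\lambda=1+1/B$, let $m=O(B\Lambda)$ be the least integer with $\lambda^m>n$, and let $\delta=1/(2m)$. Algorithm 2 receives a $\beta$-approximation $\tilde K$ of $K$ with $\beta=\delta/(100B)$. It defines $\tilde\rho_x$ and $\tilde d_x(y)$ like $\rho_x$ and $d_x(y)$, with $\tilde K^{-1}$ in place of $\Gamma$.

**Algorithm 2: CarveBuckets$(\tilde K)$**

Split $V$ into *classes* $\{x:B^i\le\tilde\rho_x<B^{i+1}\}$. For each class, let $Y$ be its vertex set and let $\varrho=\frac34B^i$. Repeat the following *round* until $Y$ is empty.

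1. Set $Y'\gets Y$, and write $\mathrm{Ball}(x,r)=\{y\in Y':\tilde d_x(y)\le r\delta\}$ for the current $Y'$. For $r=m-1,\dots,0$, and as long as some $x\in Y'$ has $|\mathrm{Ball}(x,r)|\ge\lambda^r$:
   - make $\mathrm{Ball}(x,r)$ the next *core*, with center $x$;
   - delete $\mathrm{Ball}(x,r+1)$ from $Y'$.

   Let $C_1,C_2,\dots$ be the cores in order of creation, and let $F$ be their union.
2. For $y\notin F$, consider the index of the first core visited by the killed walk from $y$, taken to be $0$ if there is none. Estimate the expectation of each binary digit of this index to within $1/10$, and round. This gives a label for $y$. Let $U_j$ consist of $C_j$ and the vertices outside $F$ with label $j$.
3. Let $\mathrm{dep}_j$ be the number of departures from $(C_j,U_j)$. Estimate $\mathbb E_\nu[\mathrm{dep}_j]$ to within $1/\varrho$. If the estimate is at most $49B/(\delta\varrho)$, make $C_j$ a bucket with region $U_j$, and remove it from $Y$.

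The next lemma is our main technical statement.

**Lemma 1 (Bucketing).** *Algorithm 2 runs for at most $\Delta=O(\kappa^2)$ rounds in total. It partitions $V$ into buckets with the following properties.*

1. *Every vertex lies in at most $\Delta$ regions.*
2. *If $u$ and $v$ are in the same bucket, then $h_v(u)\ge1/(8B)$.*
3. *For every bucket $C$ and every start vertex, the expected number of departures from $(C,U_C)$ is at most $100B^2/\delta$.*

We first record the accuracy of the estimates. By Facts 1 and 2 there are $O(\kappa)$ classes, and any $x,y$ in one class satisfy
$$\varrho\le\rho_x\le2B\varrho,\qquad|\tilde d_x(y)-d_x(y)|\le\frac{2\beta\sqrt{2B}+2\beta}{1-2\beta}\le\frac\delta4. \tag{4}$$

The proof rests on two claims. The first says that the boundary of a ball is rarely crossed. Given thresholds $0<h_-<h_+$ and a finite sequence of numbers, delete the entries in $(h_-,h_+)$. A *peak* is a maximal block of consecutive remaining entries that are at least $h_+$.

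**Claim 1 (Few Peaks).** *Let $f$ be $h_x$ or $h_x^*$. The expected number of peaks of $f$ along the $\nu$-walk is at most $1/(\rho_x(h_+-h_-))$.*

*Proof.* The values of $h_x$ along the walk, set to $0$ after its death, form a nonnegative supermartingale with initial mean $1/\rho_x$. By the maximal inequality, a first peak occurs with probability at most $1/(\rho_xh_+)$. Once the value has fallen to $h_-$ or below, another peak occurs with conditional probability at most $h_-/h_+$. Summing the geometric series gives the bound.

For $h^*_x$, apply the same argument to the reversed walk of Fact 1. Reversal changes neither the number of peaks nor the probability of visiting $x$. ∎

The second claim bounds the traffic between the cores of one round. Each time the walk visits $F$, write down the index of the core. Let $\mathrm{runs}_j$ be the number of maximal runs of $j$ in this sequence.

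**Claim 2 (Few Runs).** *In every round, $|F|\ge(1-1/B)|Y|$ and*
$$\sum_j|C_j|\,\mathbb E_\nu[\mathrm{runs}_j]\le\frac{16}{\delta\varrho}|F|.$$

*Proof.* When the loop reaches the value $r$, every $x\in Y'$ has $|\mathrm{Ball}(x,r+1)|<\lambda^{r+1}$. This holds because the previous value was exhausted, or because $\lambda^m>n$. Balls only shrink afterwards. So a core created at value $r$ has at least $\lambda^r$ vertices, and fewer than $\lambda^{r+1}$ vertices are deleted when it is created, the core included.

The value $r=0$ empties $Y'$. It follows that $|F|\ge|Y|/\lambda\ge(1-1/B)|Y|$, and that
$$|C_j|\le2|C_i|\quad\text{whenever }i<j. \tag{5}$$

Let $C_i$ have center $x$ and value $r$. Put $h_+=1-(r+\frac14)\delta\ge\frac12$ and $h_-=h_+-\delta/2$. By (4):

- on $C_i$, both $h_x$ and $h^*_x$ are at least $h_+$;
- at each vertex of a later core, at least one of them is at most $h_-$.

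Let $\mathrm{peaks}_i$ be the total number of peaks of these two functions. Claim 1 gives $\mathbb E_\nu[\mathrm{peaks}_i]\le4/(\delta\varrho)$.

Consider two consecutive visits to $F$. If the first is in $C_i$ and the second is in a later core, then one of these peaks ends between the two visits. If the first is in a later core and the second is in $C_i$, then one of these peaks begins between them. Hence each of the two events happens at most $\mathrm{peaks}_i$ times. Also $\mathrm{peaks}_i\ge1$ if the last run has index $i$.

Give a run of $j$ the cost $|C_j|$. The runs followed by a later core cost at most $\sum_i|C_i|\,\mathrm{peaks}_i$ in total, and so does the last run. By (5), the runs followed by an earlier core cost at most twice this sum. Thus $\sum_j|C_j|\,\mathrm{runs}_j\le4\sum_i|C_i|\,\mathrm{peaks}_i$. Now take expectations. ∎

**Proof of Lemma 1.** Fix a round. The sets $U_j$ are disjoint, and $U_j\cap F=C_j$. Suppose that the first core visited from $y$ is $C_j$ with probability at least $2/3$. Then every digit is rounded to the corresponding digit of $j$, so $y\in U_j$.

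Hence a walk that has just left $U_j$ has probability at least $1/3$ of ending its current run of $j$. Death also ends the run. So for each $u\in C_j$, a visit to $u$ is the last of its run with at least one third of the probability that it is a departure. Multiplying by $\pi_u$ and summing gives
$$\mathbb E_\nu[\mathrm{dep}_j]\le3\,\mathbb E_\nu[\mathrm{runs}_j].$$

By Claim 2 and Markov's inequality, the cores with $\mathbb E_\nu[\mathrm{dep}_j]>48B/(\delta\varrho)$ contain at most $|F|/B$ vertices. All other cores become buckets. So a round multiplies $|Y|$ by at most $2/B\le B^{-1/2}$, and each class takes $O(\kappa)$ rounds. This bounds the number of rounds. Since the regions of one round are disjoint, it also proves (1).

Let $u,v$ lie in a bucket with center $x$. Then $h_x(u)\ge1/2$. By Fact 1 and (4), $h_v(x)=h_x^*(v)\rho_x/\rho_v\ge1/(4B)$. Now (2) follows from $h_v(u)\ge h_x(u)h_v(x)$.

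A bucket $C_j$ has $\mathbb E_\nu[\mathrm{dep}_j]\le50B/(\delta\varrho)$. For $u\in C_j$, the strong Markov property at the first visit to $u$ gives $\mathbb E_\nu[\mathrm{dep}_j]\ge\mathbb E_u[\mathrm{dep}_j]/\rho_u$. So $\mathbb E_u[\mathrm{dep}_j]\le100B^2/\delta$ by (4). For any other start vertex, wait for the first visit to $C_j$. This proves (3). ∎

**Lemma 2 (Typical Walks).** *There is an $M=\hat O(1)$ such that w.h.p. the killed walk from $s$ has the following properties.*

- *(a) It has length $O(\Lambda T)$, and it visits each vertex $v$ at most $O(\Lambda g_v)$ times.*
- *(b) It has at most $M$ departures from $(C,U_C)$, for each bucket $C$.*
- *(c) The sum $Z$ of $g_v$ over all vertices $v$ of all visited buckets is $\hat O(T)$.*

*Proof.* (a) The number of vertices on the walk is geometric with mean $\ell=T+1$. Given that $v$ is visited, the number of visits is geometric with mean $g_v$.

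(b) By Lemma 1(3), from any start there are $\lceil200B^2/\delta\rceil$ or more departures with probability at most $1/2$. Restart the count when the last of these departures is completed by leaving $U_C$ or dying. This is a stopping time, so there are $O(\Lambda)$ restarts w.h.p.

(c) Let $v\in C$. By Lemma 1(2), every start vertex $y$ satisfies
$$N(y,v)=h_v(y)g_v\ge\Pr\nolimits_y[\text{the walk visits }C]\cdot g_v/(8B).$$
Summing over $v\in V$ gives $\mathbb E_y[Z]\le8B\ell$. In particular, a single bucket contributes at most $8B\ell$. Restart the count whenever it reaches $16B\ell$. Each stretch contributes at most $24B\ell$, and each further restart has conditional probability at most $1/2$. So $Z=O(B\ell\Lambda)$ w.h.p. ∎

**Theorem 2 (Correctness of Algorithm 1).** *Run Algorithm 1 with an unlimited supply of steps and tables. Then it ends after at most $\Delta+1$ generations, and its output is distributed exactly as the killed walk from $s$. Moreover, w.h.p. the following hold in every generation.*

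1. *The stacks and tables prescribed in lines 3(a) and 3(b) suffice.*
2. *Every vertex lies in the domains of $\hat O(1)$ pieces.*
3. *The list and the prescribed stacks have total size $\hat O(T)$.*

*Proof.* **Depth.** A piece at depth $r$ has $r$ distinct open buckets. Its domain is nonempty and lies in all of their regions. So $r\le\Delta$ by Lemma 1(1).

**Distribution.** Fix a piece, and cut a path from $a$ to $b$ in $U$ into segments from left to right.

- A segment that starts at an open vertex consists of that vertex alone.
- A segment that starts in a bucket $C\notin\mathcal O$ continues for as long as the path stays in $S=U\cap U_C$.

The *outline* of the path is the list $(u_1,z_1),\dots,(u_t,z_t)$ of the first and last vertices of its segments. Let $n_i=1$ for a segment of the first kind, and $n_i=N_{S_i}(u_i,z_i)$ for one of the second kind.

The paths with a given outline are obtained by freely choosing a path from $u_i$ to $z_i$ in $S_i$ for each segment of the second kind. So, conditioned on the outline of the bridge, these segments are independent bridges. With $u_{t+1}=\bot$, the outline has probability
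$$\frac1{\phi(a)}\prod_{i\le t}n_i\prod_{i<t}Q(z_i,u_{i+1})=\prod_{i\le t}\frac{n_i\,q(z_i,u_{i+1})}{\phi(u_i)}.$$
Each sample read in line 3(c) comes from a stack position or a table that has not been inspected before. By (2) and (3), the algorithm therefore emits this outline with the same probability.

By induction from the deepest pieces upwards, every piece expands into its bridge. The killed walk from $s$ ends at $b$ with probability $N(s,b)/\ell$, and given $b$ it is the bridge from $s$ to $b$ in $V$. So the output has the claimed law.

**Resources.** Assume that the output has the properties in Lemma 2. The pieces of one generation occupy disjoint time intervals of the output. Property (a) shows that the stacks suffice and that the list has size $\hat O(T)$.

Consider a child created for a bucket $C$, and suppose that it is not the last item emitted by its parent. Its interval starts in $C$, stays in $U_C$, and is followed by a vertex outside $U_C$. So the interval contains a departure from $(C,U_C)$. By (b), a generation has at most $M$ such children for each $C$, over all parents together. Hence $M+1$ tables suffice.

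Let $n_r(v)$ be the number of pieces at depth $r$ whose domain contains $v$. The vertex $v$ lies in at most $\Delta$ regions. Each parent has only one last item, and the domain of a child lies in that of its parent. Therefore
$$n_{r+1}(v)\le n_r(v)+\Delta M,\qquad\text{and so}\qquad n_r(v)\le1+\Delta^2M=\hat O(1).$$

Finally, every open bucket is visited by the output, since it contains the first vertex of some piece. So the stacks of one generation have total size $O((1+\Delta^2M)\Lambda Z)$, which is $\hat O(T)$ by (c). ∎

### 3.3 Maintenance of sketches

After one pass to find the out-degrees, we access the stream in two ways. Let $f(u,v)$ be a function that can be evaluated from memory.

- One pass computes $\sum_{u,v}w_{uv}f(u,v)$. In particular, it multiplies a stored vector by $Q_U$, $K_U$ or their transposes.
- If $f\ge0$, then $O(\kappa)$ passes and $\hat O(1)$ space draw a pair with probability proportional to $w_{uv}f(u,v)$. Choose the base-$B$ digits of the pair one at a time, using $B$ sums for each digit.

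Both operations are linear in $w$, so deletions cause no difficulty. Any number of them can share the same passes.

In Lemmas 3–5, $\gamma$ is any value in $[1/T,2nB]$, and a scaling $\pi$ for it is in memory. Lemma 6 shows how to find the scaling.

**Lemma 3 (Sparsifier).** *Let $U\subseteq V$ and $1/\beta=\hat O(1)$. In $O(\kappa^3)$ passes and $\hat O(|U|)$ space, one can compute w.h.p. a $\beta$-approximation $\tilde K$ of $K_U$ that can be applied to vectors within that space.*

*Proof.* Store the diagonal of $K_U$. It remains to approximate the matrix $A$ of (1), whose nonzero entries lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$. We work in phases, and each phase stores a partition of $U$. Let $A'$ consist of the entries of $A$ whose endpoints were separated by every earlier partition. Put
$$L=\sum_{u,v}A'_{uv}\mathbf b_{uv}\mathbf b_{uv}^\top,\qquad D_u=L_{uu},\qquad D=\mathrm{diag}(D_u),$$
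and ignore vertices with $D_u=0$. By (1), $x^\top Lx\le2\|x\|_K^2$.

*Step 1: an undirected sparsifier.* We maintain a graph $H$, supported on the edges of $L$, whose Laplacian satisfies $\pm(L_H-L)\preceq\frac14(L+\mu I)$. The empty graph works for a suitable $\mu=2^{O(\Lambda)}$. To pass from $\mu$ to $\mu'=\mu/B$, let
$$r_e=2B\,\mathbf b_e^\top(L_H+\mu I)^{-1}\mathbf b_e\ \ge\ \mathbf b_e^\top(L+\mu'I)^{-1}\mathbf b_e.$$
Then $Z=\sum_eA'_er_e\le3B|U|$. Draw $O(B|U|\Lambda)$ pairs with probabilities $A'_er_e/Z$, and let the new $L_H$ be the average of the matrices $(Z/r_e)\mathbf b_e\mathbf b_e^\top$. Fact 3, applied after conjugating by $(L+\mu'I)^{-1/2}$, restores the invariant w.h.p.

After $O(\kappa)$ such steps, $\mu$ is below the least nonzero eigenvalue of $L$. At that point $\frac12L\preceq L_H\preceq2L$.

*Step 2: a partition.* Apply Fact 4 to $H$ with $\zeta=1/(4B)$. Cut values and degrees of $H$ and $L$ agree within a factor $2$. So at most a $1/B$ fraction of the weight of $A'$ runs between parts. Let $J$ be the matrix that replaces a vector by its $D$-weighted mean on each part. Then
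$$\|D^{1/2}(I-J)x\|_2^2\le O(B^2\Lambda^2)\,\|x\|_K^2. \tag{6}$$

*Step 3: sampling within parts.* Let $A''$ consist of the entries of $A'$ inside parts, and suppose that it is nonzero. Put $Z=\sum_{u,v}A''_{uv}(1/D_u+1/D_v)\le|U|$. Draw pairs with probabilities $A''_{uv}(1/D_u+1/D_v)/Z$, and let $\hat A$ be the average of the matrices $Z\chi_u\chi_v^\top/(1/D_u+1/D_v)$. It has mean $A''$.

After conjugation by $D^{-1/2}$, each sampled matrix has norm at most $Z$. Its two second moments are diagonal. The entries of one are $Z\sum_vA''_{uv}/(D_u+D_v)\le Z$, and the other is symmetric to this. By Fact 3, $O(|U|\Lambda/\beta_1^2)$ samples give $\|D^{-1/2}(\hat A-A'')D^{-1/2}\|\le\beta_1$ w.h.p.

Replace $A''$ by
$$A''+(I-J)^\top(\hat A-A'')(I-J)=(I-J)^\top\hat A(I-J)+J^\top A''+A''J-J^\top A''J.$$
Since $A''$ is block diagonal, the last three terms depend only on its row and column sums, which take one pass. By (6), the error in the bilinear form is $O(\beta_1B^2\Lambda^2)\|x\|_K\|y\|_K$.

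After $O(\kappa)$ phases no entry of $A$ remains. A suitable $\beta_1=1/\hat O(1)$ makes the total error at most $\beta$. Each phase takes $O(\kappa^2)$ passes. ∎

Applying $\tilde K^{-1}$ needs no pass and only $\hat O(|U|)$ space. Indeed, the symmetric part of $\tilde K$ is positive definite, so the iteration $x\gets x+\tau(y-\tilde Kx)$ converges for a small step size $\tau=2^{-O(\Lambda)}$. The same holds for $(L_H+\mu I)^{-1}$.

**Lemma 4 (Solver).** *Let $U\subseteq V$, and let $y$ be a stored vector with entries of magnitude at most $2^{O(\Lambda)}$. In $O(\kappa^3)$ passes and $\hat O(|U|)$ space, one can compute $N_Uy$ or $N_U^\top y$ w.h.p., to any prescribed entrywise error $2^{-O(\kappa^2\Lambda)}$.*

*Proof.* We have $N_U=K_U^{-1}\Pi_U$. Apply Lemma 3 with $\beta=1/(2B)$, and iterate $x\gets x+\tilde K^{-1}(\Pi_Uy-K_Ux)$ from $x=0$. Each iteration takes one pass and, by Fact 2, divides the error in $\|\cdot\|_K$ by at least $B$. The transpose is handled in the same way, because $\tilde K^\top$ approximates $K_U^\top$ in the same norm. ∎

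The next lemma samples from all rows of an inverse at once. The samples are correlated, as a table allows.

**Lemma 5 (Sampling From All Rows).** *Let $\bar N$ be $N_U$ or $N_U^\top$. Let $e\ge0$ be a stored vector with entries at most $2^{O(\Lambda)}$, and let $\theta\ge2^{-O(\kappa^2\Lambda)}$. In $O(\kappa^3)$ passes and $\hat O(|U|)$ space, one can draw vertices $(z(u))_{u\in U}$ with the following guarantee. Whenever $(\bar Ne)(u)\ge\theta$, the law of $z(u)$ is within total variation distance $2^{-c\Lambda}$ of*
$$p(z)=\bar N(u,z)e(z)/(\bar Ne)(u).$$

*Proof.* We make $O(\Lambda^2)$ independent trials, shared by all $u$. A trial draws

- a unit-rate Poisson process of points $(z_i,t_i)\in U\times(0,1]$,
- random signs $\sigma_{ij}$ for $1\le j\le O(\Lambda)$, and
- a threshold $\tau$, uniform in $[1,2]$.

Fix $u$ and give point $i$ the weight $a_i=p(z_i)/t_i$. Consider the measurements
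$$m_0=\sum_ia_i,\qquad m_j=\sum_i\sigma_{ij}a_i,\qquad m'_l=\sum_i(-1)^{\text{bit }l\text{ of }z_i}a_i.$$
The trial is *accepted* if $\min_{j\ge1}|m_j|-0.9\,m_0\ge\tau$. We read the bits of $z(u)$ from the signs of the $m'_l$ in the first accepted trial. Assume first that the measurements are exact.

Call a point *near* if $t_i\le p(z_i)$, and *far* otherwise. The near points are independent of the far ones. Their values $1/a_i$ form a unit-rate Poisson process on $(0,1]$, and their vertices $z_i$ are independent marks with law $p$.

*Some trial is accepted.* The far points have expected total weight $\sum_zp(z)\ln(1/p(z))\le\Lambda$. So with probability $\Omega(1/\Lambda)$, their total weight is at most $2\Lambda$ and there is exactly one near point, whose weight is at least $60\Lambda$. Such a trial is accepted. Hence w.h.p. some trial is accepted.

*Accepted trials have a dominant point.* If $\max_ia_i\le\frac23m_0$, then $\mathbb E[m_j^2]\le\frac23m_0^2$ over the signs. So each $j$ independently has $|m_j|>0.9\,m_0$ with probability at most $0.83$. Thus w.h.p. every accepted trial has a point of weight above $\frac23m_0$. Acceptance forces $m_0\ge10$. So this point is near, every $|m'_l|$ is at least $3$, and the signs of the $m'_l$ spell its vertex.

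*The law is correct.* Acceptance and dominance depend only on weights, signs and thresholds. Conditioned on these, the vertex of a near point has law $p$.

*Implementation.* Each measurement equals $(\bar Ny)(u)/(\bar Ne)(u)$ for a vector $y$ that does not depend on $u$. W.h.p. there are $\hat O(|U|)$ points, all with $t_i\ge2^{-O(\Lambda)}$. So $\hat O(1)$ parallel calls to Lemma 4 give all measurements, for all $u$ with $(\bar Ne)(u)\ge\theta$, to any prescribed error $\xi=2^{-O(\Lambda)}$. Since $\tau$ is uniform, this changes an acceptance decision with probability $O(\xi)$. It does not change the sign of a number of magnitude at least $3$. ∎

**Lemma 6 (Scaling).** *A scaling for $\gamma=1/T$ can be computed w.h.p. in $O(\kappa^5)$ passes and $\hat O(n)$ space.*

*Proof.* If $\gamma\ge2n$, the constant vector $\ell/n$ is a scaling. Start from the least such $\gamma$ of the form $B^i/T$. It suffices to pass from $\gamma$ to $\gamma/B$ in $O(\kappa^4)$ passes, since this is done $O(\kappa)$ times.

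The matrix $\Psi_\gamma=N/\ell=\gamma((1+\gamma)I-P)^{-1}$ is stochastic. Writing $\Psi=\Psi_\gamma$, a Neumann series gives
$$\Psi_{\gamma/B}=\frac1B\sum_{j\ge1}(1-1/B)^{j-1}\Psi^j.$$
Let $\ell'=1+B/\gamma$. The vector $\frac{\ell'}n\Psi_{\gamma/B}^\top\mathbf 1$ is a scaling for $\gamma/B$, with uniform $\nu$. An approximation with $\ell_1$ error $1/(8n)$ is also a scaling, once one entry is adjusted to make the sum $\ell'$. So it suffices to compute $(\Psi^\top)^j\mathbf 1$ for all $j\le t=O(B\Lambda)$, to a small enough error $2^{-O(\Lambda)}$.

Computing these powers one after another would take too many passes when $B$ is large. We therefore improve all of them together. For $r\ge0$ define, entrywise,
$$f^{r}_0=\mathbf 1,\qquad f^r_{j+1}=\min\{B^r,\ \mathbf 1+\Psi^\top f^r_j\}.$$
Then $f^0_j=\mathbf 1$, and induction on $j$ gives $f^r_j\le f^{r+1}_j\le Bf^r_j$. Once $B^r\ge n(t+1)$ the cap is inactive, and $f_j^r-f^r_{j-1}=(\Psi^\top)^j\mathbf 1$.

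*One refinement.* Fix $r$ and write $f_j=f_j^r$. Suppose that we hold vectors $x_0,\dots,x_t$ with
$$\tfrac12\le x_j\le2f_j,\qquad|f_j-x_j|\le\sigma x_j,\qquad\text{where }2^{-O(\Lambda)}\le\sigma\le2B.$$
We show how to find vectors $x'_j$ with $|x_j'-f_j|\le\frac{\sigma}{8B}f_j$ in $O(\kappa^3)$ passes.

Let $\beta=1/(16Bt)$. For all $j$ in parallel, compute $\Psi^\top x_j$ by Lemma 4, and run Lemma 5 independently $O(\Lambda/\beta^2)$ times with $\bar N=N^\top$ and $e=x_j$. Since $N^\top x_j\ge x_j\ge\frac12$, every vertex $v$ receives independent samples $u$ with probability proportional to $\Psi(u,v)x_j(u)$, up to negligible total variation error.

The rest is done in memory. Set $x'_0=\mathbf 1$. For $j=0,1,\dots$, estimate $(\Psi^\top x'_j)(v)$ by $(\Psi^\top x_j)(v)$ times the sample mean of $x'_j(u)/x_j(u)$. Add $1$ and cap at $B^r$ to get $x'_{j+1}(v)$.

Let $\varepsilon_j=\max_v|x'_j(v)/f_j(v)-1|$, and assume inductively that $\varepsilon_j\le\sigma/(8B)$. Then $|x_j'/x_j-1|\le\sigma+\varepsilon_j(1+\sigma)\le2\sigma$. The samples for index $j$ are independent of $x'_j$. By Hoeffding's inequality, and allowing $\beta\sigma$ for the error of the solver, the estimate errs w.h.p. by at most
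$$\beta\sigma(\Psi^\top x_j)(v)+\beta\sigma\le2\beta\sigma\,\bigl(1+(\Psi^\top f_j)(v)\bigr).$$
Capping does not increase relative error. So $\varepsilon_{j+1}\le\varepsilon_j+2\beta\sigma$, and all $\varepsilon_j$ stay at most $2t\beta\sigma=\sigma/(8B)$.

*Iterating.* An approximation of $f^{r}$ with relative error $1/4$ meets the hypothesis for $f^{r+1}$ with $\sigma=2B$. One refinement then approximates $f^{r+1}$ with relative error $1/4$. After $O(\kappa)$ refinements the cap is inactive. From then on, relative error $\varepsilon\le1/4$ meets the hypothesis with $\sigma=2\varepsilon$, and a refinement reduces it to $\varepsilon/(4B)$. Another $O(\kappa)$ refinements reach the required accuracy. ∎

### 3.4 Proof of Theorem 1

**The buckets.** Compute a scaling by Lemma 6 and $\tilde K$ by Lemma 3. Line 1 of Algorithm 2 needs no pass, because entries of $\tilde K^{-1}$ can be recomputed from memory when needed.

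The expectations in line 2 are the entries of $N_{V\setminus F}Q_{V\setminus F,F}\,y$, where $y$ lists one digit of the core index of each vertex of $F$. For line 3, write $C=C_j$ and $S=U_j\setminus C_j$. Then
$$\mathbb E_\nu[\mathrm{dep}_j]=\pi_C^\top\bigl(\mathbf 1-Q_C\mathbf 1-Q_{C,S}N_SQ_{S,C}\mathbf 1\bigr).$$
The sets $U_j$ are disjoint, so Lemma 4 implements a round in $O(\kappa^3)$ passes and $\hat O(n)$ space. All rounds together take $O(\kappa^5)$ passes. The numbers $\pi_v\tilde\rho_v$ are within a factor $2$ of $g_v$, and we use them to set the stack heights.

**The precision needed.** Let $\eta=2^{-c\Lambda}$ and $\theta=\eta^{2\Delta+2}=2^{-O(\kappa^2\Lambda)}$. We show that w.h.p. the exact process of Theorem 2 reads samples only at vertices with $\phi(u)\ge\theta$. For a jump through $S$, write $e(z)=\sum_{y\in(U\setminus S)\cup\{\bot\}}q(z,y)$, so that $e(z)\le\phi(z)\le\ell$. There are three kinds of bad event.

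- The first piece has $N(s,b)<\eta$. This has probability at most $n\eta$.
- A bridge visits a vertex $u$ with $\phi(u)<\eta\phi(a)$. Its expected number of visits to $u$ is $N_U(a,u)\phi(u)/\phi(a)$, so this has probability at most $\ell\eta$.
- A jump from $u$ has $N_S(u,z)<\eta\phi(u)$. It picks $z$ with probability $N_S(u,z)e(z)/\phi(u)$, so this has probability at most $n\ell\eta$.

The expected number of pieces is at most $(\Delta+1)\ell$, so w.h.p. no bad event occurs. Now $N_S(u,z)$ is the value of the child's function $\phi$ at its first vertex. By induction, all values of $\phi$ met at depth $r$ are at least $\eta^{2r+2}\ge\theta$.

**One generation.** The endpoint in line 2 of Algorithm 1 is drawn after computing $N^\top\chi_s$ by Lemma 4. For each piece, Lemma 4 gives a vector $\tilde\phi\ge0$ with entrywise error at most $\eta\theta/\ell$. Define $\tilde q$ and $\tilde e$ from it.

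Draw steps from $v$ directly from the stream, with probabilities proportional to $\tilde q(v,\cdot)$. To build a table for $S$, run Lemma 5 with $N_S$, $\tilde e$ and threshold $\theta/2$. Independently, for each $z\in S$, draw $y(z)\in(U\setminus S)\cup\{\bot\}$ with probability proportional to $\tilde q(z,\cdot)$. The entry for $u$ is $(z(u),y(z(u)))$. Each step and each table uses fresh randomness.

Replacing $q$ by $\tilde q$ changes the numerators in (2) or (3) by at most $\eta\theta$ in total. So whenever $\phi(u)\ge\theta$, the next sample read is within total variation distance $O(\eta)$ of its exact law, conditioned on those read before. Couple the implementation with the exact process, one sample at a time. W.h.p. only $\hat O(T)$ samples are read, so the two agree w.h.p.

**Pass and space analysis.** All pieces of a generation share the same $O(\kappa^3)$ passes, so Algorithm 1 takes $O(\kappa^5)$ passes. Apart from its stacks, a piece with domain $U$ uses space
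$$\hat O\Bigl(|U|+(M+1)\sum_C|U\cap U_C|\Bigr)=\hat O(|U|),$$
by Lemma 1(1). By Theorem 2, the total space is $\hat O(n+T)$ w.h.p. The algorithm aborts if it would exceed these bounds or if it runs out of samples.

A killed walk survives $T$ steps with probability $(1+1/T)^{-T}\ge1/3$. Given that it does, its first $T$ steps form a random walk from $s$. Run $O(\Lambda)$ independent copies in parallel, and output the first $T$ steps of the first copy that is long enough. For large enough $c$, all the error probabilities sum to at most $2^{-\Lambda}\le\epsilon$.

The space is $O((n+T)(B\Lambda)^{c_0})$ for an absolute constant $c_0\ge1$. Taking $B=\max\{4,\lfloor2^{\Lambda/(c_0k)}\rfloor\}$ gives $\kappa=O(k)$ and the space bound of Theorem 1. ∎

## A Supplementary material

The proof of Lemma 3 uses two standard facts.

**Fact 3 (Matrix Bernstein Inequality [20]).** *Let $X$ be a random square matrix of dimension at most $n$. Suppose that $\|X\|\le Z$ always, and that $\|\mathbb E[XX^\top]\|$ and $\|\mathbb E[X^\top X]\|$ are at most $Z$. For $\beta\in(0,1]$, the average of $t$ independent copies of $X$ is within $\beta$ of $\mathbb E[X]$ in operator norm, except with probability $2n\exp(-\Omega(t\beta^2/Z))$.*

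**Fact 4 (Expander Decomposition, see [11]).** *Let $H$ be a stored undirected graph on at most $n$ vertices, with weights between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$, and let $\zeta\in(0,1)$. With $\Lambda^{O(1)}$ extra bits per vertex, one can find a partition of its vertices that cuts at most a $\zeta$ fraction of the weight and satisfies, for all $x$,*
$$\sum_{\text{parts }S}\ \min_{a\in\mathbb R}\sum_{u\in S}\deg_H(u)(x_u-a)^2\le O(\Lambda^2/\zeta^2)\,x^\top L_Hx.$$

*Proof.* Measure volumes by degrees in $H$, and let $\varphi=\Theta(\zeta/\Lambda)$. Split a part as long as it has a cut whose weight is less than $\varphi$ times the volume of the smaller side. A vertex of positive degree is on the smaller side $O(\Lambda)$ times, which bounds the weight that is cut. Cheeger's inequality on each final part, with self-loops added to preserve degrees, gives the displayed bound. ∎
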